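\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rk}[thm]{Remark}

\begin{document}
\title{A non commutative Carleson--Hunt theorem for $p>4/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
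We prove that the Fourier series of an operator valued function in $L_p$ converges bilaterally almost uniformly for every $4/3<p<\infty$. The values may lie in any semifinite von Neumann algebra. The convergence follows from a maximal inequality for the partial sums in the spaces $\Lambda_p$ of Cadilhac and Ricard. The proof combines a jump inequality, obtained from convex trace functionals, with an induction on stopping projections.

\smallskip
\noindent\textbf{Keywords.} Carleson operator, non commutative maximal inequalities, weak type inequalities, Schur multipliers.

\smallskip
\noindent\textbf{2020 Mathematics Subject Classification.} 46L52, 42A20, 46L51.
\end{abstract}

\section{Introduction}

For a function $f$ on the circle, the pointwise behaviour of the partial sums
$$S_Nf(s)=\sum_{|k|\leq N}\widehat f(k)e^{iks}$$
is governed by $\sup_N|S_Nf|$. Carleson \cite{Car} and Hunt \cite{Hunt} proved that this function belongs to $L_p$ whenever $f$ does, $1<p<\infty$. If $f$ is operator valued, the supremum no longer exists. Both the inequality and the convergence must then be expressed with projections or majorants, as for martingales and ergodic averages \cite{Cuc,J,JX}. The resulting theory covers Fej\'er and Bochner--Riesz means \cite{CXY,HWW}, Ces\`aro means of Vilenkin series \cite{JLZZ} and maximal singular integrals \cite{HWWX}. It relies largely on comparisons with positive maps, which are not available for the partial sums themselves.

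In \cite{CR}, Cadilhac and Ricard introduced a scale of weak maximal norms designed for non positive maps, and named the matrix valued Carleson operator as a natural candidate for it. The purpose of this paper is to bound that operator in their scale, in a range that goes well below $L_2$.

We first recall the definitions. Let $(\M,\tau)$ be a von Neumann algebra with a normal semifinite faithful trace, and let $\R=L_\infty(\bT)\overline\otimes\M$ carry the product trace, still denoted by $\tau$. For a sequence $x=(x_N)$ in $L_p(\R)$, set
$$\mu(x,t)=\inf_{\tau(1-e)\leq t}\ \sup_N\|ex_Ne\|,\qquad \|x\|_{\Lambda_p(\R;\ell_\infty)}=\|\mu(x,\cdot)\|_{L_p(0,\infty)},$$
where $e$ runs over the projections of $\R$. For scalar functions, this is the $L_p$-norm of $\sup_N|x_N|$. The sequence converges \emph{bilaterally almost uniformly} (b.a.u.) to $x_\infty$ if, for every $\eps>0$, there is a projection $e$ with $\tau(1-e)\leq\eps$ and $\|e(x_N-x_\infty)e\|\to0$.

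\begin{thm}\label{main}
Let $4/3<p<\infty$ and $f\in L_p(\R)$.
\begin{enumerate}
\item For every $\lambda>0$, there is a projection $e\in\R$ such that
$$\tau(1-e)\leq C_p^p\lambda^{-p}\|f\|_p^p\qquad\text{and}\qquad\forall N\geq0,\quad\|eS_N(f)e\|\leq\lambda.$$
\item $\|(S_Nf)_{N\geq0}\|_{\Lambda_p(\R;\ell_\infty)}\leq C_p\|f\|_p$.
\item $S_Nf$ converges b.a.u.\ to $f$.
\end{enumerate}
The constant $C_p$ depends only on $p$.
\end{thm}

We know of no published result of this kind for the full sequence of partial sums, for any finite $p$. The Banach valued Carleson theorems of Hyt\"onen and Lacey \cite{HL} apply to Schatten classes, but they bound the scalar function $\sup_N\|S_Nf(s)\|_{S_p}$. This does not provide a projection whose trace is controlled independently of the size of the matrices. Theorem \ref{main} leaves aside the exponents $1<p\leq4/3$, and we do not claim the strong type inequality in the sense of \cite{J}.

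The theorem is deduced from an estimate for a trilinear Schur multiplier. Let $(\N,\tau)$ be a von Neumann algebra with a normal faithful finite trace. A \emph{grading} is a self-adjoint element $X\in\N$ whose spectrum is a finite set of even integers (the parity is only a convenience). We write $X_U=1_U(X)$ and $X_x=X_{\{x\}}$. Given three gradings, which need not commute, set
$$T(a,b)=\sum_{x+y+z>0}X_xaY_ybZ_z,\qquad\Gamma(a,b,c)=\Gamma_{X,Y,Z}(a,b,c)=\tau\big(T(a,b)c\big).$$
For $r=1,2$, let $B_r(m)$ be the set of contractions $x$ with $\|x\|_r^r\leq m$.

\begin{thm}\label{tri}
Let $0<m\leq M$ and $\eps>0$. For all $a\in B_1(m)$ and $b,c\in B_2(M)$,
$$|\Gamma(a,b,c)|\leq C_\eps\,m^{3/4}M^{1/4}(M/m)^\eps.$$
\end{thm}

An $L_2$ theory would only give $(mM)^{1/2}$. The gain comes from two ingredients. The first is a jump inequality (Proposition \ref{jump}), which bounds $\|T(a,b)\|_2$ in terms of the \emph{operator norms} of local partial sums. It yields a gain $\delta^{1/4}$ when $a$ is spread along $X$ with density $\delta$. The second reduces a general $a$ to this situation. We build stopping projections by a minimax argument. After the stopping time we round the gradings, so that what remains is again a form of type $\Gamma$, with a smaller input.

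Several ideas are borrowed. We take the use of a convex trace functional of cubic growth as an energy for a triangular form from the work of OpenAI on the triangular Hilbert transform \cite{OAI}. Proposition \ref{jump} is modelled on the variational Carleson theorem \cite{OSTTW} and on the approach to variation by real interpolation of \cite{PX88}. The stopping argument combines Nikishin--Maurey factorization with the factorization behind Arveson's distance formula \cite{Arv}, in the spirit of the good-$\lambda$ inequalities of \cite{JOW}. Lemma \ref{split} follows the use of outer functions in \cite{Pis}, and the final transference is in the style of \cite{NR}.

Section \ref{prelim} collects the tools. Section \ref{sec:L2} contains the $L_2$ estimates, Section \ref{sec:stop} proves Theorem \ref{tri}, and Section \ref{sec:fourier} proves Theorem \ref{main}.

\section{Preliminaries}\label{prelim}

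Until the end of Section \ref{sec:stop}, the trace of $\N$ is finite, and no constant depends on $\tau(1)$. The letter $C$ denotes an absolute constant. When $0<m\leq M$ are given, we write
$$R=M/m,\qquad\Theta=(1+\log R)^2.$$

\subsection{Non commutative integration}

We refer to \cite{PX} for background. Cuculescu's construction \cite{Cuc} reads as follows. Given an increasing filtration $(\N_k)_{k\geq0}$ with expectations $\E_k$, an element $x\in L_1(\N)^+$ and $\lambda>0$, there are decreasing projections $q_k\in\N_k$ such that
\begin{equation}\label{cuc}
q_k\E_k(x)q_k\leq\lambda,\qquad\tau(1-q_k)\leq\|x\|_1/\lambda.
\end{equation}
We also use the boundedness of triangular truncations. If $(p_j)$ and $(p_i')$ are finite families of disjoint projections, then
\begin{equation}\label{trunc}
\Big\|\sum_{j\geq i}p_jxp_i'\Big\|_r\leq C_r\|x\|_r,\qquad1<r<\infty.
\end{equation}

A \emph{flag} is a sequence of projections $1=q_{-1}\geq q_0\geq\dots\geq q_n=0$. Given two flags, we say that $a$ is \emph{$(q,q')$-triangular} if $(1-q_k)aq_k'=0$ for all $k$. The $(q,q)$-triangular operators form an algebra $\A_q$, and left multiplication by $\A_q$ preserves $(q,q')$-triangularity.

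Block Gaussian elimination gives the \emph{Cholesky factorization}: any invertible $w\geq0$ is of the form $gg^*$, where $g,g^{-1}\in\A_q$ and the block diagonal part $g_0$ of $g$ is positive. By multiplicativity of the Fuglede--Kadison determinant, $\tau(\log w)=2\tau(\log g_0)$. Apply this to $1+w$ for an arbitrary $w\geq0$, and set $h=g^{-1}$. Since $\|1-h\|_2^2\leq2\tau(1-g_0^{-1})\leq2\tau(\log g_0)$, we obtain
\begin{equation}\label{outer}
h\in\A_q,\qquad h^*h=(1+w)^{-1},\qquad\|1-h\|_2^2\leq\tau\big(\log(1+w)\big).
\end{equation}

\begin{lemma}\label{split}
Let $q,q'$ be flags, $0<\eta\leq1$ and $R\geq1$. Any $a\in B_1(m)$ can be written $a=C_\eta R^\eta(a_1+a_2^*)+a_3$, where $a_1\in B_1(m)$ is $(q,q')$-triangular, $a_2\in B_1(m)$ is $(q',q)$-triangular, and $\|a_3\|_2\leq C_\eta\sqrt m/R$.
\end{lemma}

\begin{proof}
By \eqref{trunc}, $a=x+x'^*$, where $x$ is $(q,q')$-triangular, $x'$ is $(q',q)$-triangular, and both have $L_r$-norm at most $C_rm^{1/r}$ for all $1<r<\infty$. By symmetry, it suffices to treat $x$.

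Take $h_1$ as in \eqref{outer} with $w=(R^{-\eta}|x^*|)^{4/\eta}$, and put $y=h_1x$. Then $\|y\|_\infty\leq R^\eta$ and $\|1-h_1\|_2^2\leq C_\eta mR^{-4}$. As $\|1-h_1\|_\infty\leq2$,
$$\|x-y\|_2\leq\|1-h_1\|_4\|x\|_4\leq C_\eta\sqrt m/R.$$
Next take $h_2$ as in \eqref{outer} with $w=R^8|y^*|^2$. Then $\|h_2y\|_\infty\leq R^{-4}$, so $\|h_2y\|_2^2\leq R^{-2}\|y\|_{3/2}^{3/2}\leq CmR^{-2}$. With $r=1+\eta/4$, we have $\|1-h_2\|_2^2\leq C_\eta R^{4r}m$, and therefore
$$\|(1-h_2)y\|_1\leq\|1-h_2\|_{r'}\|y\|_r\leq C_\eta R^\eta m.$$
The operator $(1-h_2)y$ is $(q,q')$-triangular and has norm at most $2R^\eta$.
\end{proof}

\subsection{Convex trace functionals}

Call $\phi\in C^1(\mathbb R^+)$ \emph{admissible} if $\phi(0)=0$ and $\phi'$ is non-negative and operator monotone. For positive operators, set
$$\Phi(A)=\tau(\phi(A)),\qquad\Delta(A,B)=\Phi(A+B)-\Phi(A)-\Phi(B).$$
By convexity, $\Phi$ decreases under block diagonal projections. The formula $\Phi(A+H)-\Phi(H)=\int_0^1\tau(A\phi'(tA+H))\,dt$ shows that this difference increases with $H$. In other words,
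\begin{equation}\label{super}
\Phi(A+H)+\Phi(B+H)\leq\Phi(A+B+H)+\Phi(H).
\end{equation}
Hence $\Delta$ is non-negative, increases in each variable, and satisfies
\begin{equation}\label{subadd}
\Delta(A_0,B)+\Delta(A_1,B)\leq\Delta(A_0+A_1,B)+\Delta(A_0,A_1).
\end{equation}
We need two admissible functions. The first is $t^2/2$, for which $\Delta(A,B)=\tau(AB)$. The second is
\begin{equation}\label{phi}
\phi(t)=\sum_{i\geq0}8^{-i}\big(4^it-\log(1+4^it)\big).
\end{equation}
With $\psi(t)=t/(1+t)$, its derivative is $\sum_i2^{-i}\psi(4^it)$, which lies in $[0,2]$.

\begin{lemma}\label{trace}
Let $\phi$ be given by \eqref{phi}.
\begin{enumerate}
\item $\Delta(A,B)\geq\sum_{i\geq0}8^{-i}\tau\big(\psi(4^iA)\psi(4^iB)\big)$.
\item If $A\geq0$ and $H=xx^*+A$, then
$$\Phi\big((x+g)(x+g)^*+A\big)\leq\Phi(H)+2\Re\tau\big(x^*\phi'(H)g\big)+C\|g\|_2^2.$$
\item If $a,b,c$ are contractions, then
$$|\tau(abc)|\leq C\big(\Delta(a^*a,bb^*)+\Delta(b^*b,cc^*)+\Delta(c^*c,aa^*)\big).$$
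\end{enumerate}
\end{lemma}

\begin{proof}
(1) Taking determinants in $1+A+B=(1+A)\big(1-\psi(A)\psi(B)\big)(1+B)$ gives
$$\tau\big(\log(1+A)+\log(1+B)-\log(1+A+B)\big)=\sum_{j\geq1}\frac1j\tau\big((\psi(A)\psi(B))^j\big)\geq\tau\big(\psi(A)\psi(B)\big).$$
Apply this to $4^iA$ and $4^iB$, and sum.

(2) The function $\chi(t)=\phi(t^2)$ satisfies $\chi''\leq6$, so $y\mapsto\tau(3y^2-\chi(y))$ is convex on self-adjoint operators. Write the tangent inequality at the self-adjoint dilation of the row $(x,A^{1/2})$.

(3) Set $a_i=a1_{(2^{-i-1},2^{-i}]}(|a|)$ and $a_{\geq i}=\sum_{j\geq i}a_j$, and do the same for $b$ and $c$. Expand $\tau(abc)$ and group the terms according to which of the three indices is smallest. Up to a cyclic permutation, we must bound $\sum_i\tau(a_ib_{\geq i}c_{\geq i})$, or the same sum with some strict inequalities, which is treated identically. If $r_i$ and $l_i$ are the right and left supports of $a_i$, then
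$$|\tau(a_ib_{\geq i}c_{\geq i})|\leq2^{-i}\|r_ib_{\geq i}\|_2\|c_{\geq i}l_i\|_2.$$
We have $r_i\leq5\psi(4^ia^*a)$ and $b_{\geq i}b_{\geq i}^*\leq2\cdot4^{-i}\psi(4^ibb^*)$, and similarly for $l_i$ and $c_{\geq i}$. The Cauchy--Schwarz inequality and (1) conclude the proof.
\end{proof}

\section{$L_2$ estimates for triangular sums}\label{sec:L2}

\subsection{Tiles and cubes}

Let $\D_k$ be the partition of $\bZ$ into the intervals $[j2^k,(j+1)2^k)$. For a grading $X$, the maps
$$\E_k^X(x)=\sum_{I\in\D_k}X_IxX_I$$
are the conditional expectations onto an increasing filtration $(\N_k^X)_{k\geq0}$.

Fix gradings $X,Y,Z$, and $n\geq1$ such that their spectra lie in $(-2^n,2^n)$. A \emph{tile} of level $k\leq n$ is a square $\pi=I\times K\subset[-2^n,2^n)^2$ with $I,K\in\D_k$. If $k<n$, its parent is denoted by $\hat\pi$. Let $N_\pi$ be the smallest \emph{odd} multiple of $2^k$ that is strictly larger than $-\min I-\min K$.

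Suppose that $k<n$, and let $t$ be the value of $-\min I-\min K$ for the parent. Then $N_{\hat\pi}\in\{t+2\cdot2^k,t+4\cdot2^k\}$ and $N_\pi\in\{t-2^k,t+2^k\}$. Thus
$$U_\pi=[N_\pi,N_{\hat\pi})$$
is a union of $1$, $3$ or $5$ intervals of $\D_k$. Given $a,b\in\N$, set
$$L_\pi=X_IaY_{[N_\pi,\infty)}bZ_K,\qquad G_\pi=X_IaY_{U_\pi}bZ_K,\qquad\text{so that}\qquad L_\pi=X_IL_{\hat\pi}Z_K+G_\pi.$$
Since the spectra are even, $T(a,b)$ is the orthogonal sum of the $L_\pi$ of level $0$.

For $k<n$, let $\W_k$ be the family of cubes $I\times J\times K$, where $I\times K$ is a tile of level $k$, $J\in\D_k$ and $J\subset U_{I\times K}$. The cubes of $\W=\bigcup_k\W_k$ are pairwise disjoint. For $k\leq n$, let $\T_k$ be the family of dyadic cubes of level $k$ that strictly contain a cube of $\W$. The sum $\min I+\min J+\min K$ lies in $(0,5\cdot2^k]$ on $\W_k$, hence in $[-2\cdot2^k,2\cdot2^k]$ on $\T_k$. In particular, \emph{two sides of a cube of $\T_k$ determine the third up to five choices}, and $\T_n$ has at most $20$ elements.

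For an admissible $\phi$ and a cube $Q=I\times J\times K$, put $\Delta_Q(a,b)=\Delta(|X_IaY_J|^2,|Z_Kb^*Y_J|^2)$, and define
$$\B_k(a,b)=\sum_{Q\in\T_k}\Delta_Q(a,b)+10\sum_{I,J\in\D_k}\Phi(|X_IaY_J|^2)+10\sum_{J,K\in\D_k}\Phi(|Y_JbZ_K|^2).$$

\begin{lemma}\label{cubes}
For $1\leq k\leq n$, we have $\sum_{Q\in\W_{k-1}}\Delta_Q(a,b)\leq\B_k(a,b)-\B_{k-1}(a,b)$.
\end{lemma}

\begin{proof}
Let $Q=I\times J\times K\in\T_k$, $A=|X_IaY_J|^2$ and $B=|Z_Kb^*Y_J|^2$. For each half $J'$ of $J$, set $A'=Y_{J'}AY_{J'}$ and $B'=Y_{J'}BY_{J'}$. Since $\sum_{J'}\Phi(A'+B')\leq\Phi(A+B)$,
$$\sum_{J'}\Delta(A',B')\leq\Delta(A,B)+\Big(\Phi(A)-\sum_{J'}\Phi(A')\Big)+\Big(\Phi(B)-\sum_{J'}\Phi(B')\Big).$$
Halving $I$ and $K$ gives $A'=A_0+A_1$ and $B'=B_0+B_1$. By \eqref{subadd},
$$\sum_{i,j}\Delta(A_i,B_j)\leq\Delta(A',B')+2\Delta(A_0,A_1)+\Delta(B_0,B_1).$$
Let $d_{IJ}=\Phi(A)-\sum_{J'}(\Phi(A_0)+\Phi(A_1))\geq0$, and define $d_{JK}$ from $B$ in the same way. We have shown that the eight children $Q'$ of $Q$ satisfy
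$$\sum_{Q'}\Delta_{Q'}\leq\Delta_Q+2d_{IJ}+2d_{JK}.$$
Sum over $\T_k$. Each $d_{IJ}$ or $d_{JK}$ occurs at most five times, and the children include the two disjoint families $\W_{k-1}$ and $\T_{k-1}$.
\end{proof}

\subsection{A jump inequality}

\begin{prop}\label{jump}
Let $s=\max_\pi\|L_\pi\|_\infty$ and $\G=\sum_\pi\|G_\pi\|_2^2$. Then
$$\|T(a,b)\|_2^2\leq C\big(s\|a\|_2\|b\|_2+\G\big).$$
\end{prop}

\begin{proof}
Multiplying $a$ and $b$ by scalars, we may assume that $s=1$ and $\|a\|_2^2=\|b\|_2^2=m$. We use the function \eqref{phi}. As $\phi(t)\leq2t$, Lemma \ref{cubes} gives
\begin{equation}\label{Wsum}
\sum_{Q\in\W}\Delta_Q(a,b)\leq\B_n(a,b)\leq Cm.
\end{equation}
Write $A(I,U)=X_IaY_Ua^*X_I$ and $B(K,U)=Z_Kb^*Y_UbZ_K$. To a tile $\pi=I\times K$ of level $k$, attach the window $W_\pi=[N_\pi-5\cdot2^k,N_\pi)$. If $k<n$, then $W_\pi$ and $U_\pi$ are disjoint subsets of $W_{\hat\pi}$. Let $\theta\in(0,1)$ be a small constant, on which $C$ will not depend. For $k<n$, set
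$$V_\pi=\theta X_IL_{\hat\pi}Z_K,\qquad H_\pi=V_\pi V_\pi^*+A(I,W_\pi),\qquad H_\pi'=V_\pi^*V_\pi+B(K,W_\pi).$$
Thus $\theta L_\pi=V_\pi+\theta G_\pi$. The quantity to be controlled is the finite sum
$$D=\sum_\pi\Big(\Delta\big(H_\pi,A(I,U_\pi)\big)+\Delta\big(H_\pi',B(K,U_\pi)\big)\Big).$$

\smallskip
\emph{Step 1.} We claim that, for any contractions $c_\pi$ with $c_\pi^*c_\pi\leq H_\pi$ and $c_\pi c_\pi^*\leq H_\pi'$,
\begin{equation}\label{test}
\sum_\pi|\tau(c_\pi G_\pi)|\leq C(m+\G+D).
\end{equation}
Fix $\pi$ and drop it from the notation. Let $e$ and $e'$ be the spectral projections of $A=A(I,U)$ and $B=B(K,U)$ for $(1,\infty)$. Decompose
$$G=eG+(1-e)Ge'+\sum_{J\subset U}\big((1-e)X_IaY_J\big)\big(Y_JbZ_K(1-e')\big).$$
The first term contributes at most $\|ce\|_2\|G\|_2$, and Lemma \ref{trace}(1) gives
$$\|ce\|_2^2\leq4\tau\big(\psi(c^*c)\psi(A)\big)\leq4\Delta(H,A).$$
The second is handled in the same way, with $\Delta(H',B)$. The last sum has at most five terms. In each of them, the two factors $a',b'$ are contractions with $a'a'^*\leq A$ and $b'^*b'\leq B$. By Lemma \ref{trace}(3) and the monotonicity of $\Delta$,
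$$|\tau(a'b'c)|\leq C\big(\Delta_{I\times J\times K}(a,b)+\Delta(H',B)+\Delta(H,A)\big).$$
Summing and using \eqref{Wsum}, we get \eqref{test}.

\smallskip
\emph{Step 2.} We estimate the energy lost by the windows. Let $\V_k$ be the family of intervals $[j2^k,(j+5)2^k)$, $j\in\bZ$. Since $5$ is odd, each element of $\V_{k-1}$ is a half $W^\pm$ of exactly one $W\in\V_k$. The sum
$$\sum_{I\in\D_k,\,W\in\V_k}\Phi(A(I,W))$$
is at most $10m$. When $k$ is replaced by $k-1$, it decreases by the sum of the non-negative terms
$$d(I,W)=\Phi(A(I,W))-\sum_{I'}\Phi(A(I',W))\qquad\text{and}\qquad\Delta\big(A(I',W^-),A(I',W^+)\big),$$
where $I'$ runs over the halves of $I$.

If $\pi$ has level $k<n$, then $N_\pi$ is an odd multiple of $2^k$. Hence $W_\pi$ is the left half of an element of $\V_{k+1}$ whose right half contains $U_\pi$. Moreover, at most two tiles of a given level share the same $I$ and the same $N_\pi$. Therefore
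\begin{equation}\label{windows}
\sum_{\text{level}\geq1}d(I,W_\pi)+\sum_{\text{level}<n}\Delta\big(A(I,W_\pi),A(I,U_\pi)\big)\leq Cm.
\end{equation}

\smallskip
\emph{Step 3.} Put $F(P,A)=\Phi(P+A)-\Phi(A)\geq0$. By \eqref{super}, $F$ is superadditive in $P$ and increasing in $A$. Let
$$F_\pi=F\big(\theta^2L_\pi L_\pi^*,A(I,W_\pi)\big).$$
Fix a tile $\rho=I_0\times K_0$ of level at least $1$, and let $\pi=I\times K$ run over its four children. Take the block diagonal part in $I$, then use superadditivity in $K$. This gives
$$\sum_\pi F\big(V_\pi V_\pi^*,A(I,W_\rho)\big)\leq F_\rho+d(I_0,W_\rho).$$
Since $A(I,W_\rho)\geq A(I,W_\pi)+A(I,U_\pi)$, the term of index $\pi$ on the left is at least
$$F\big(V_\pi V_\pi^*,A(I,W_\pi)\big)+\Delta\big(H_\pi,A(I,U_\pi)\big)-\Delta\big(A(I,W_\pi),A(I,U_\pi)\big).$$
Finally, by Lemma \ref{trace}(2),
$$F_\pi\leq F\big(V_\pi V_\pi^*,A(I,W_\pi)\big)+4\theta|\tau(c_\pi G_\pi)|+C\theta^2\|G_\pi\|_2^2,\qquad c_\pi=\tfrac12V_\pi^*\phi'(H_\pi).$$
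These $c_\pi$ are allowed in \eqref{test}. Indeed, $c_\pi c_\pi^*\leq V_\pi^*V_\pi$ and $c_\pi^*c_\pi\leq\frac14\phi'(H_\pi)H_\pi\phi'(H_\pi)\leq H_\pi$.

Each of the four tiles of level $n$ satisfies $\|L_\rho\|_2^2\leq\|L_\rho\|_1\leq m$, so that $F_\rho\leq2m$. Telescoping, and using \eqref{test} and \eqref{windows}, we find
$$\sum_\pi\Delta\big(H_\pi,A(I,U_\pi)\big)\leq Cm+C\theta(m+\G+D).$$
Taking adjoints exchanges $(a,X)$ with $(b^*,Z)$ and gives the same bound for the other half of $D$. We now fix $\theta$ small enough to obtain $D\leq C(m+\G)$.

\smallskip
\emph{Step 4.} We have $\sum_\pi\|V_\pi\|_2^2=\theta^2\|L_\rho\|_2^2$, the sum being over the children of $\rho$. Hence
$$\|T(a,b)\|_2^2=\sum_{\text{level }n}\|L_\rho\|_2^2+\sum_{\text{level}<n}\Big(\frac2\theta\Re\tau(V_\pi^*G_\pi)+\|G_\pi\|_2^2\Big).$$
It remains to apply \eqref{test} with $c_\pi=V_\pi^*$.
\end{proof}

\subsection{Flat operators}

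In this subsection, $0<m\leq M$ and $0<\delta\leq1$. We are given $u\in B_2(m)$, $b\in B_2(M)$, a contraction $v$ and decreasing projections $(P_k)_{k\geq0}$. With $p_k=P_{k-1}-P_k$, we assume that
\begin{equation}\label{flat}
\sum_{k\geq1}\|vp_k\|_2^2\leq m\qquad\text{and}\qquad\forall k\geq0,\ \forall I\in\D_k,\quad\|X_IvP_k\|_\infty^2\leq\delta.
\end{equation}
Set $a_k=vP_ku^*$, and let $j_0\geq0$ be the least integer such that $4^{j_0}m\geq M$.

\begin{lemma}\label{square}
Under these assumptions,
$$\sum_{k<n}\ \sum_{I\times J\times K\in\W_k}\|X_Ia_kY_JbZ_K\|_2^2\leq C\Theta\sqrt\delta\,m.$$
\end{lemma}

\begin{proof}
Apply \eqref{cuc} to $uu^*$ and the filtration $(\N_k^Y)$ at the heights $4^{-j}$, and take infima of the resulting projections. We get projections $e_k^j\in\N_k^Y$, $0\leq j\leq j_0$, that decrease in $k$ and in $j$, with
$$e_k^0=1,\qquad e_k^j\E_k^Y(uu^*)e_k^j\leq4^{-j},\qquad\tau(1-e_k^j)\leq2\cdot4^jm.$$
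Put $e_k^{j_0+1}=0$. Fix $j\leq j_0$ and write
$$\lambda=4^{-j},\qquad e_k^+=e_k^j,\qquad e_k^-=e_k^{j+1},\qquad r_k=e_k^+-e_k^-.$$
As $j$ varies, the $r_k$ add up to $1$. By the triangle inequality, it suffices to prove the bound $C\sqrt\delta\,m$ with $a_k$ replaced by $a_kr_k$. Note that
\begin{equation}\label{smallb}
\|(1-e_k^\pm)b\|_2^2\leq Cm/\lambda.
\end{equation}
For $I,J\in\D_k$ and $k\geq1$, splitting each interval in two gives
\begin{equation}\label{norms}
\|X_IvP_{k-1}\|_\infty^2\leq2\delta,\qquad\|u^*e_{k-1}^+Y_J\|_\infty^2\leq2\lambda.
\end{equation}

We use Lemma \ref{cubes} with $\phi(t)=t^2/2$ and the pairs
$$\alpha_k=t^{1/4}a_ke_k^+,\qquad\beta_k=t^{-1/4}(1-e_k^-)b,\qquad\text{where }t=(\lambda\sqrt\delta)^{-1}.$$
For a cube $Q$ of level at least $k$, we have $\Delta_Q(\alpha_k,\beta_k)=\|X_Ia_kr_kY_JbZ_K\|_2^2$. So the sum to be estimated is at most
\begin{equation}\label{tele}
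\B_n(\alpha_n,\beta_n)+\sum_{k=1}^n\big(\B_k(\alpha_{k-1},\beta_{k-1})-\B_k(\alpha_k,\beta_k)\big).
\end{equation}
The first term is at most $C(\delta m+t\delta\lambda m+t^{-1}m/\lambda)\leq C\sqrt\delta\,m$.

In the $k$-th difference, the part of $\B_k$ that involves only $\beta$ does not increase, because $1-e_{k-1}^-\leq1-e_k^-$. For the two other parts, we first change the projections $e^\pm$, and then $a_k$. Write $f_k^\pm=e_{k-1}^\pm-e_k^\pm$. For each sign, these projections are disjoint, and $f_k^\pm$ commutes with $Y_J$ for $J\in\D_k$. Each of the four estimates below is understood after summation over $k$.

\smallskip
\emph{The quartic part, change of $e^+$.} Let $y=X_Ia_ke_{k-1}^+Y_J$ and $d=X_Ia_kf_k^+Y_J$. Then $yy^*=(y-d)(y-d)^*+dd^*$, so by \eqref{norms},
$$\|y\|_4^4-\|y-d\|_4^4\leq2\|y\|_\infty^2\|d\|_2^2\leq8\delta\lambda\|d\|_2^2.$$
The total is at most $8\delta\lambda\sum_k\|u^*f_k^+\|_2^2\leq8\delta\lambda m$.

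\smallskip
\emph{The quartic part, change of $a$.} Let $y=X_Ia_{k-1}e_{k-1}^+Y_J$ and $d=X_Ivp_ku^*e_{k-1}^+Y_J$. By convexity,
$$\|y\|_4^4-\|y-d\|_4^4\leq4|\tau(d^*yy^*y)|\leq4\|p_kv^*yy^*\|_2\|yup_k\|_2.$$
By \eqref{norms}, $\sum_J(yy^*)^2\leq8\delta^2\lambda X_I$ and $\sum_Iy^*y\leq2\lambda Y_J$. The total is therefore at most $16\delta\lambda\sum_k\|vp_k\|_2\|up_k\|_2\leq16\delta\lambda m$.

After multiplication by $t$, both of these contributions are at most $C\sqrt\delta\,m$.

\smallskip
\emph{The part over $\T_k$, change of $r$.} Let $y=X_Ia_kr_{k-1}Y_JbZ_K$ and $d=X_Ia_k(f_k^+-f_k^-)Y_JbZ_K$. Since $\|y\|_\infty\leq2\sqrt{\delta\lambda}$,
$$\|y\|_2^2-\|y-d\|_2^2\leq2|\tau(y^*d)|\leq4\sqrt{\delta\lambda}\sum_\pm\|X_Ia_kf_k^\pm Y_J\|_2\|Y_Jf_k^\pm bZ_K\|_2.$$
By the bounded multiplicity of $\T_k$ and \eqref{smallb}, the total is at most
$$C\sqrt{\delta\lambda}\sum_{k,\pm}\|u^*f_k^\pm\|_2\|f_k^\pm b\|_2\leq C\sqrt\delta\,m.$$

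\smallskip
\emph{The part over $\T_k$, change of $a$.} Let $y=X_Ia_{k-1}r_{k-1}Y_JbZ_K$ and $d=X_Ivp_ku^*r_{k-1}Y_JbZ_K$. Then
$$2|\tau(d^*y)|\leq2\|p_kv^*y\|_2\|Z_Kb^*Y_Jr_{k-1}up_k\|_2,\qquad\sum_{J,K}yy^*\leq2\delta X_I.$$
Using the bounded multiplicity again, the total is at most $C\sqrt\delta\sum_k\|vp_k\|_2\|up_k\|_2\leq C\sqrt\delta\,m$. This bounds \eqref{tele} as required.
\end{proof}

\begin{prop}\label{flatprop}
Assume \eqref{flat} and
\begin{equation}\label{cancel}
\forall k\geq0,\ \forall N\in2^k\bZ,\qquad(1-P_k)u^*Y_{[N,\infty)}b=0.
\end{equation}
Then $\|T(vu^*,b)\|_2\leq C\Theta\,\delta^{1/4}\sqrt m$.
\end{prop}

\begin{proof}
As $N$ decreases, the maps
$$x\mapsto Y_{[N,\infty)}xY_{[N,\infty)}+\sum_{y<N}Y_yxY_y$$
are the expectations of an increasing filtration. By \eqref{cuc}, there are projections $e_j$ such that $\tau(1-e_j)\leq4^jm$ and $\|u^*Y_{[N,\infty)}e_j\|_\infty\leq2^{-j}$ for all $N$. Let $f_j$ be the largest projection such that $(1-e_i)bf_j=0$ for $1\leq i\leq j$. Then $f_0=1$, the $f_j$ decrease, and $\tau(1-f_j)\leq2\cdot4^jm$. Put $b_j=b(f_j-f_{j+1})$ for $j<j_0$, and $b_{j_0}=bf_{j_0}$. We have $b=\sum_jb_j$ and
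$$\|u^*Y_{[N,\infty)}b_j\|_\infty\leq2^{-j},\qquad\|b_j\|_2\leq C2^j\sqrt m.$$
Each $b_j$ belongs to $B_2(M)$ and satisfies \eqref{cancel}. Hence, for the pair $(vu^*,b_j)$ and a tile of level $k$,
$$L_\pi=(X_IvP_k)\big(u^*Y_{[N_\pi,\infty)}b_j\big)Z_K,\qquad G_\pi=X_Ia_kY_{U_\pi}b_jZ_K.$$
The first formula gives $s\leq2^{-j}\sqrt\delta$. The second and Lemma \ref{square} give $\G\leq C\Theta\sqrt\delta\,m$. Proposition \ref{jump} then yields $\|T(vu^*,b_j)\|_2^2\leq C\Theta\sqrt\delta\,m$, and we sum over $j\leq j_0$.
\end{proof}

The form $\Gamma$ has the symmetries
\begin{equation}\label{sym}
\Gamma_{X,Y,Z}(a,b,c)=\Gamma_{Y,Z,X}(b,c,a)=\overline{\Gamma_{Y,X,Z}(a^*,c^*,b^*)}.
\end{equation}
Taking $v=P_k=1$ and $\delta=1$ in Proposition \ref{flatprop}, we obtain the following.

\begin{cor}\label{base}
If $0<m\leq M$, $a\in B_2(m)$ and $b\in B_2(M)$, then $|\Gamma(a,b,c)|\leq C\Theta\sqrt m\,\|c\|_2$. The same holds after any permutation of the roles of $a,b,c$.
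\end{cor}

\section{Beyond flatness: stopping projections}\label{sec:stop}

\subsection{Rounding a grading}

We keep the gradings $X,Y,Z$ and the integer $n$. A flag $q'$ is \emph{adapted} to $Y$ if $q_k'\in\N_k^Y$ for $0\leq k\leq n$. In that case, $q_{i-1}'-q_i'$ commutes with $Y^{(i)}=2^i\lfloor2^{-i}Y\rfloor$, so that
$$Y^{q'}=\sum_{i=0}^n(q_{i-1}'-q_i')Y^{(i)}$$
is again a grading. If $i\leq k$ and $N\in2^k\bZ$, then $Y^{(i)}$ and $Y$ have the same spectral projection for $[N,\infty)$. Hence
\begin{equation}\label{round}
\forall\,0\leq k\leq n,\ \forall N\in2^k\bZ,\qquad(1-q_k')\big(Y_{[N,\infty)}-Y^{q'}_{[N,\infty)}\big)=0.
\end{equation}

In the next lemma, it is essential that the flag $q$ does not depend on $q'$.

\begin{lemma}\label{stop}
Let $0<m\leq M'\leq M$, $\kappa\geq1$, $b\in B_2(M)$ and $c\in B_2(M')$. There is a flag $q$ adapted to $X$, with $\tau(1-q_{n-1})\leq M'/\kappa$, that has the following property. For every flag $q'$ adapted to $Y$ and every $(q,q')$-triangular $a\in B_1(m)$,
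$$\big|\Gamma_{X,Y,Z}(a,b,c)-\Gamma_{X,Y^{q'},Z}(a,b,c)\big|\leq C\kappa\Theta\,m^{3/4}M^{1/4}.$$
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of all $\sigma=(q',P,u,v)$, where $q'$ is a flag adapted to $Y$, $P$ is an arbitrary flag, $u,v\in B_2(m)$ and $u^*$ is $(P,q')$-triangular. Define
$$g(\sigma)=\Re\big(\Gamma_{X,Y,Z}-\Gamma_{X,Y^{q'},Z}\big)(vu^*,b,c),\qquad w(\sigma)=\sum_{k=0}^{n-1}\E_k^X\big(v(P_k-P_{k+1})v^*\big).$$
Note that $\E_k^X(vP_kv^*)\leq\E_k^X(w(\sigma))$ for $0\leq k<n$.

\smallskip
\emph{Step 1.} We show that, for any $\sigma_1,\dots,\sigma_d\in\Sigma$,
\begin{equation}\label{mixed}
\frac1d\sum_{i=1}^dg(\sigma_i)\leq C\Theta\sqrt{mM'}\,\Big\|\frac1d\sum_{i=1}^dw(\sigma_i)\Big\|_\infty^{1/4}.
\end{equation}
We work in $\N\otimes\mathbb M_d\otimes\mathbb M_2$, with the trace $\tau\otimes\frac1d\mathrm{Tr}\otimes\mathrm{Tr}$. Let $f_1,\dots,f_d$ be the diagonal matrix units of $\mathbb M_d$, and let $h_1,\dots,h_d$ be the rank one projections onto the Fourier basis. Thus $h_jf_ih_j=h_j/d$. Put $\Omega=2^{n+1}\sum_jjh_j$. Write $\sigma_i=(q'^i,P^i,u_i,v_i)$, with $P_k^i=0$ for $k\geq n$, and set
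\begin{align*}
\widetilde X&=(X\otimes1+1\otimes\Omega)\otimes1,&\widetilde Z&=(Z\otimes1-1\otimes\Omega)\otimes1,\\
\widetilde Y&=\sum_i\big(Y\otimes f_i\otimes e_{11}+Y^{q'^i}\otimes f_i\otimes e_{22}\big),&\widetilde P_k&=\sum_iP_k^i\otimes f_i\otimes1,\\
\widetilde u&=2^{-1/2}\sum_iu_i\otimes f_i\otimes(e_{11}+e_{21}),&\widetilde v&=\sum_iv_i\otimes f_i\otimes e_{11},\\
\widetilde b&=2^{-1/2}\,b\otimes1\otimes(e_{11}-e_{21}),&\widetilde c&=c\otimes1\otimes e_{11}.
\end{align*}
Then $\widetilde u,\widetilde v\in B_2(m)$, $\widetilde b\in B_2(M)$ and $\widetilde c\in B_2(M')$. For $U\subset\bZ$,
$$\widetilde u^*\widetilde Y_U\widetilde b=\frac12\sum_iu_i^*\big(Y_U-Y_U^{q'^i}\big)b\otimes f_i\otimes e_{11}.$$
So \eqref{cancel} follows from \eqref{round} and the triangularity of $u_i^*$.

For $k<n$ and $I\in\D_k$, a nonzero $\widetilde X_I$ is of the form $X_{I'}\otimes h_j\otimes1$ with $I'\in\D_k$. Therefore
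$$\|\widetilde X_I\widetilde v\widetilde P_k\|_\infty^2\leq\Big\|\frac1d\sum_i\E_k^X(v_iP_k^iv_i^*)\Big\|_\infty\leq\Big\|\frac1d\sum_iw(\sigma_i)\Big\|_\infty.$$
Thus \eqref{flat} holds as soon as $\delta$ is at least the minimum of the last norm and $1$. Finally, $\widetilde c$ commutes with $\Omega$, and hence
$$\sum_{x+z>-y}\widetilde Z_z\widetilde c\widetilde X_x=\Big(\sum_{x+z>-y}Z_zcX_x\Big)\otimes1\otimes e_{11}.$$
The left-hand side of \eqref{mixed} is then $2\Re\Gamma_{\widetilde X,\widetilde Y,\widetilde Z}(\widetilde v\widetilde u^*,\widetilde b,\widetilde c)$, and Proposition \ref{flatprop} proves \eqref{mixed}.

\smallskip
\emph{Step 2.} Set $\delta_0=m/M'$ and $\beta=C\Theta\delta_0^{1/4}\sqrt{mM'}\leq C\Theta m^{3/4}M^{1/4}$. By rational approximation, \eqref{mixed} extends to every finitely supported probability $\nu$ on $\Sigma$. It implies
$$\int g\,d\nu\leq\beta\Big(1+\delta_0^{-1}\Big\|\int w\,d\nu\Big\|_\infty\Big).$$
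Ky Fan's minimax theorem \cite{Fan}, applied on the weak-$*$ compact state space of $\N$, gives a state $\omega$ such that
\begin{equation}\label{nik}
\forall\sigma\in\Sigma,\qquad g(\sigma)\leq\beta\big(1+\delta_0^{-1}\omega(w(\sigma))\big).
\end{equation}

We may replace $\omega$ by its normal part. Indeed, every nonzero projection dominates a nonzero projection on which the singular part vanishes \cite[Theorem III.3.8]{Tak}. Working under each $X_x$, we find projections $e_\alpha\in\N_0^X$ that increase to $1$ and on which the singular part vanishes. Replacing $v$ by $e_\alpha v$ turns $w(\sigma)$ into $e_\alpha w(\sigma)e_\alpha$, and we pass to the limit in \eqref{nik}. Thus \eqref{nik} holds with $\omega=\tau(B\,\cdot)$, for some $B\geq0$ with $\tau(B)\leq1$.

\smallskip
\emph{Step 3.} Let $q_0,\dots,q_{n-1}$ be given by \eqref{cuc} for $B$, the filtration $(\N_k^X)$ and $\lambda=\kappa/M'$. Put $q_{-1}=1$ and $q_n=0$.

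Let $q'$ and $a$ be as in the statement. Choose $\eps>0$ with $\eps\leq\min(1,m/\tau(1))$, and factor $|a^*|+\eps=2vv^*$ with $v,v^{-1}\in\A_q$. Then $v\in B_2(m)$. The operator $u^*=2^{-1/2}v^{-1}a$ is $(q,q')$-triangular, and
$$uu^*=a^*(|a^*|+\eps)^{-1}a\leq|a|.$$
Hence $\sigma=(q',q,u,v)$ belongs to $\Sigma$, and $a=\sqrt2\,vu^*$. Since $vq_k=q_kvq_k$,
$$\tau(Bw(\sigma))=\sum_{k<n}\tau\big(q_k\E_k^X(B)q_k\,v(q_k-q_{k+1})v^*\big)\leq\kappa m/M'=\kappa\delta_0.$$
By \eqref{nik}, $g(\sigma)\leq\beta(1+\kappa)$. Multiplying $a$ by a scalar of modulus one gives the bound on the absolute value.
\end{proof}

\subsection{The trilinear estimate}

\begin{proof}[Proof of Theorem \ref{tri}]
Fix an integer $l\geq1$, and put $\kappa=R^{1/l}$ and $\eta=l^{-2}$. For $0\leq i,j\leq l$, let $\gamma(i,j)$ be the supremum of $|\Gamma(a,b,c)|$ over all finite algebras, all gradings and all
$$a\in B_1(m),\qquad b\in B_2(M\kappa^{-i}),\qquad c\in B_2(M\kappa^{-j}).$$
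By \eqref{sym}, $\gamma$ is symmetric. By Corollary \ref{base}, it is finite and $\gamma(l,j)\leq C\Theta m$. We claim that, for $i,j<l$,
\begin{equation}\label{rec}
\gamma(i,j)\leq C_\eta R^\eta\Big(\kappa\Theta m^{3/4}M^{1/4}+\gamma(i+1,j)+\gamma(i,j+1)\Big).
\end{equation}

Take $a,b,c$ as above. Lemma \ref{stop} gives a flag $q$ adapted to $X$, with $\tau(1-q_{n-1})\leq M\kappa^{-j-1}$. Applied to $(Y,X,Z)$ and $(c^*,b^*)$, it also gives a flag $q'$ adapted to $Y$, with $\tau(1-q_{n-1}')\leq M\kappa^{-i-1}$. Decompose $a$ by Lemma \ref{split} with respect to these two flags. Corollary \ref{base}, used with $m=M$, shows that
$$|\Gamma(a_3,b,c)|\leq C\sqrt M\|a_3\|_2\leq C_\eta m.$$
For $a_1$, write
\begin{multline*}
\Gamma_{X,Y,Z}(a_1,b,c)=\big(\Gamma_{X,Y,Z}-\Gamma_{X,Y^{q'},Z}\big)(a_1,b,c)\\
+\Gamma_{X,Y^{q'},Z}\big(a_1,(1-q_{n-1}')b,c\big)+\Gamma_{X,Y^{q'},Z}\big(a_1,q_{n-1}'b,c\big).
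\end{multline*}
The first term is bounded by Lemma \ref{stop}, and the second by $\gamma(i+1,j)$. On the range of $q_{n-1}'$, the grading $Y^{q'}$ coincides with $Y^{(n)}$, which only takes the values $0$ and $-2^n$. The third term is therefore
$$\sum_{y\in\{0,-2^n\}}\tau\Big(a_1q_{n-1}'Y^{(n)}_yb\sum_{x+z>-y}Z_zcX_x\Big).$$
By \eqref{trunc}, its modulus is at most $C\|a_1\|_{4/3}\|c\|_4\leq Cm^{3/4}M^{1/4}$.

By \eqref{sym}, the term $a_2^*$ is treated in the same way, with $X$ and $Y$ exchanged. It produces $\gamma(i,j+1)$, and this proves \eqref{rec}.

After at most $2l$ iterations of \eqref{rec}, one of the two indices equals $l$. Hence
$$\gamma(0,0)\leq C_lR^{2l\eta}\kappa\Theta\,m^{3/4}M^{1/4}=C_lR^{3/l}\Theta\,m^{3/4}M^{1/4}.$$
It remains to choose $l>3/\eps$.
\end{proof}

\section{Fourier series}\label{sec:fourier}

\subsection{Transference}

We return to $\R=L_\infty(\bT)\overline\otimes\M$, with $\M$ semifinite.

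\begin{prop}\label{dual}
Let $4/3<p<\infty$ and $f\in L_p(\R)$. Let $(b_N)$ and $(c_N)$ be finite sequences in $\R$ such that $\sum_Nb_Nb_N^*$ and $\sum_Nc_N^*c_N$ belong to $B_1(t)$. Assume that the $b_Nc_N$ have supports of finite trace. Then
$$\Big|\sum_N\tau\big(S_N(f)b_Nc_N\big)\Big|\leq C_p\|f\|_p\,t^{1-1/p}.$$
\end{prop}

\begin{proof}
We first show that, for $f\in B_1(m)$ and every $4/3<r<\infty$, the left-hand side is at most
\begin{equation}\label{restricted}
C_r\,m^{1/r}t^{1-1/r}.
\end{equation}
Compressions by finite projections of $\M$ and Fej\'er means preserve the norm conditions, by the Kadison--Schwarz inequality, and they converge in $L_2$. So we may assume that the trace of $\M$ is finite and that all the functions are trigonometric polynomials.

Let $x^{[d]}=(\widehat x(i-j))_{1\leq i,j\leq d}$ be the Toeplitz matrix of $x$, and give $\M\otimes\mathbb M_d$ the trace $\tau_d=\tau\otimes\frac1d\mathrm{Tr}$. The map $x\mapsto x^{[d]}$ is unital, completely positive and trace preserving. For trigonometric polynomials, $\tau_d(x^{[d]}y^{[d]}z^{[d]})\to\tau(xyz)$ as $d\to\infty$.

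Tensor with one more matrix algebra, with its usual trace, indexed by the values of $N$ and an extra symbol $*$. Set
$$a=f^{[d]}\otimes e_{**}\in B_1(m),\qquad b=\sum_Nb_N^{[d]}\otimes e_{*N}\in B_2(t),\qquad c=\sum_Nc_N^{[d]}\otimes e_{N*}\in B_2(t).$$
Let $X=\mathrm{diag}(-2i)$ and $Y=\mathrm{diag}(2j)$ act on $\mathbb M_d$. Let $Z^+=\sum_N(2N+2)e_{NN}$ and $Z^-=-\sum_N2Ne_{NN}$ act on the last factor. The condition $x+y+z>0$ reads $i-j\leq N$ for $Z^+$, and $i-j<-N$ for $Z^-$. Therefore
$$\big(\Gamma_{X,Y,Z^+}-\Gamma_{X,Y,Z^-}\big)(a,b,c)=\sum_N\tau_d\big((S_Nf)^{[d]}b_N^{[d]}c_N^{[d]}\big).$$
If $t\geq m$, Theorem \ref{tri} bounds this by $C_\eps m^{3/4}t^{1/4}(t/m)^\eps$. If $t\leq m$, Corollary \ref{base} bounds it by $Ct(1+\log(m/t))^2$. Letting $d\to\infty$ proves \eqref{restricted}.

Now let $\|f\|_p=1$, and choose $4/3<r_0<p<r_1<\infty$. Write $f=\sum_{j\in\bZ}2^jf_j$ in $L_p$, where $2^jf_j=f1_{(2^{j-1},2^j]}(|f|)$. Then $f_j\in B_1(2^{(1-j)p})$. The left-hand side is continuous in $f\in L_p$, so by \eqref{restricted} it is at most
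$$C_p\sum_j2^j\min_{r\in\{r_0,r_1\}}2^{-jp/r}t^{1-1/r}\leq C_p\,t^{1-1/p}.\qedhere$$
\end{proof}

\subsection{Maximal inequalities and convergence}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Taking the infimum of two projections, we may assume that $f$ is self-adjoint. Then so is $S_Nf$. Starting from $e_{-1}=1$, define
$$p_N^\pm=1_{(\lambda,\infty)}\big(\pm e_{N-1}S_N(f)e_{N-1}\big),\qquad e_N=e_{N-1}-p_N^+-p_N^-.$$
The projections $p_N^\pm$ are disjoint and have finite trace. Fix $N_0$, and set $t=\tau(1-e_{N_0})$. Proposition \ref{dual}, with $b_N=p_N^+-p_N^-$ and $c_N=p_N^++p_N^-$, gives
$$\lambda t\leq\sum_{N\leq N_0}\tau\big(S_N(f)(p_N^+-p_N^-)\big)\leq C_p\|f\|_p\,t^{1-1/p}.$$
Hence $e=\bigwedge_Ne_N$ satisfies $\tau(1-e)\leq(C_p\|f\|_p/\lambda)^p$, and $\|eS_N(f)e\|\leq\lambda$ for all $N$.

(2) By the Marcinkiewicz theorem of \cite[Section 4]{CR}, a sequence of linear maps that satisfies (1) for two exponents $1\leq p_0<p_1$ is bounded from $L_p$ to $\Lambda_p(\R;\ell_\infty)$ for $p_0<p<p_1$. No positivity is required there. Apply it with $4/3<p_0<p<p_1<\infty$.

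(3) Choose trigonometric polynomials $f_j$ with $\|f-f_j\|_p\leq4^{-j}$. By (1) and the Markov inequality, there are projections $e_j$ with $\tau(1-e_j)\leq C_p2^{-jp}$ and
$$\|e_j(f-f_j)e_j\|\leq2^{-j},\qquad\sup_N\|e_jS_N(f-f_j)e_j\|\leq2^{-j}.$$
Let $e=\bigwedge_{j\geq j_1}e_j$. For $j\geq j_1$ and $N\geq\deg f_j$, we have $\|e(S_Nf-f)e\|\leq2^{1-j}$. Since $\tau(1-e)\to0$ as $j_1\to\infty$, the proof is complete.
\end{proof}

\begin{rk}{\rm
The theorem also holds for the Fourier expansion associated with a weak-$*$ continuous, trace preserving action $\alpha$ of $\bT$ on $\M$. Indeed, $x\mapsto(s\mapsto\alpha_s(x))$ is a trace preserving embedding of $\M$ into $\R$ that intertwines the partial sums. So Proposition \ref{dual} holds in $\M$, and the proof above applies without change. This covers, for instance, crossed products of trace preserving actions of $\bZ$.}
\end{rk}

\begin{rk}{\rm
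The exponent $4/3$ comes from the factor $\delta^{1/4}$ in Proposition \ref{flatprop}. Section \ref{sec:stop} uses it with $\delta=m/M'$, and loses only an arbitrarily small power of $M/m$.}
\end{rk}

\end{document}
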